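\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\ol}{\overline}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jp}[1]{\langle#1\rangle}
\renewcommand{\Im}{\operatorname{Im}}

\title[GWP of the cubic NLS on closed surfaces]{Global well-posedness of the cubic nonlinear Schr\"odinger equation in $H^{1/2}$ on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the cubic nonlinear Schr\"odinger equation on an arbitrary closed Riemannian surface is globally well-posed in $H^s$ for every $s\ge1/2$. There is no size restriction in the defocusing case. In the focusing case the mass must be less than that of the ground state. For general metrics, the local theory previously required $s>1/2$ and the global theory $s>2/3$. As in the work of Herr and Kwak on the square torus, resonant interactions are estimated without loss through the geometry of rectangles, and the logarithm that remains is overcome by the divergence of the harmonic series.
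\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Sigma$ be a smooth compact Riemannian surface without boundary, with Laplace--Beltrami operator $\De$. We study the Cauchy problem
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\De u=\mu|u|^2u,\qquad u(0)=u_0\in H^s(\Sigma),
\end{equation}
where $\mu=1$ (\emph{defocusing}) or $\mu=-1$ (\emph{focusing}).

On $\R^2$, Dodson \cite{Dod} solved the defocusing problem for all data in $L^2$. On $\Sigma$, a wave of frequency $M$ is only known to disperse for a time $1/M$. Burq, G\'erard and Tzvetkov \cite{BGT04} showed that this suffices for local well-posedness when $s>1/2$, and hence for global well-posedness in the energy space. Global results below $H^1$ were obtained by Zhong \cite{Zho}, and by Hani \cite{HanG}, who reached $s>2/3$ on every closed surface.

To our knowledge, the global problem for $1/2<s\le2/3$ has remained open, even on the round sphere, where the local theory extends to $s>1/4$ \cite{BGT05}. For general metrics we know of no local result at $s=1/2$. On the square torus, the analogous gap between the local and the global theory was closed by Herr and Kwak \cite{HK1,HK2}. Here we close it for general surfaces and include the endpoint.

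We call \eqref{NLS} \emph{globally well-posed} on a subset of $H^s(\Sigma)$ if three conditions hold. Each $u_0$ in that set gives a solution $u\in C(\R;H^s)$. This is the only distributional solution in $L^\infty_{\rm loc}(\R;H^{1/2})$ with datum $u_0$. The map $u_0\mapsto u$ is continuous into $C([-T,T];H^s)$ for every $T$.

\begin{thm}[Defocusing case]\label{thm:def}
Let $\mu=1$ and $s\ge1/2$. Then \eqref{NLS} is globally well-posed on $H^s(\Sigma)$. If $1/2<s<1$, then for every $\eta>0$,
\begin{equation}\label{eq:growth}
\norm{u(t)}_{H^s}\les_{u_0,s,\eta}(1+|t|)^{\frac{2(1-s)}{2s-1}+\eta}.
\end{equation}
\end{thm}

Let $Q$ be the positive radial decaying solution of $\De Q-Q+Q^3=0$ on $\R^2$.

\begin{thm}[Focusing case]\label{thm:foc}
Let $\mu=-1$ and $s\ge1/2$. Then \eqref{NLS} is globally well-posed on $\{u_0\in H^s(\Sigma):\norm{u_0}_{L^2(\Sigma)}<\norm Q_{L^2(\R^2)}\}$, and \eqref{eq:growth} holds if $1/2<s<1$.
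\end{thm}

The mass threshold cannot be raised, since solutions with the mass of $Q$ can blow up on a flat torus \cite{BGT03}. We do not claim that the exponent $1/2$ is optimal for any particular metric.

The argument in \cite{HK1,HK2} has two steps with analogues here. First, resonant quadruples of frequencies form rectangles. Counting them through pairs of perpendicular lines, as in \cite{PS}, gives estimates on short time intervals without any loss. Second, the only loss left over is a single logarithm, which does not obstruct global existence because $\sum1/n=\infty$. On a general surface there is no lattice, so the arithmetic tools and the inverse theorem of \cite{HK2} are unavailable. We count perpendicular crossings of wave packets instead.

To state the resulting estimate, say that $f$ has \emph{frequency} $L\in\{1,2,4,\dots\}$ if its spectrum for $-\De$ lies in $[L^2/4,4L^2]$, or in $[0,4]$ when $L=1$. The known estimate is the following.

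\begin{prop}[Hani \cite{HanB}]\label{prop:Hani}
If $f$ and $g$ have frequencies $M\ge L$ and $|I|\les1/M$, then
\[
\norm{e^{it\De}f\cdot e^{it\De}g}_{L^2(I\times\Sigma)}\les(L/M)^{1/2}\norm f_{L^2}\norm g_{L^2}.
\]
\end{prop}

Throughout, the decreasing rearrangement of four frequencies $N_1,\dots,N_4$ is written $M\ge M'\ge L\ge\ell$, and we put
\[
\ell_*=\max\{\ell,M^{1/2}\}.
\]
The quadruple is \emph{balanced} if $M'\ge M/C_0$, where $C_0$ is the constant in Proposition \ref{prop:loc}. In this case Proposition \ref{prop:Hani} bounds the integral of a product of four normalized free waves by $(L\ell)^{1/2}/M$. Our main estimate improves this whenever $L^2\gg M\ell_*$.

\begin{thm}\label{thm:rect}
Let $\chi\in C_c^\infty(\R)$. Let $u_j=e^{it\De}f_j$, where $f_1,\dots,f_4$ have a balanced quadruple of frequencies. For $|\tau|\le M^{3/2}$,
\begin{equation}\label{eq:rect}
\Big|\int_{\R\times\Sigma}\chi(Mt)e^{it\tau}u_1\ol{u_2}u_3\ol{u_4}\Big|\les_\chi\Big(\frac{\ell\,\ell_*}{ML}\Big)^{1/2}\prod_{j=1}^4\norm{f_j}_{L^2}.
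\end{equation}
\end{thm}

For $L\sim M$ and $\ell=M^{1/2}$, the gain over Proposition \ref{prop:Hani} is $M^{-1/4}$. This is exactly what is needed at $s=1/2$.

Several ideas come from earlier work. Lemma \ref{lem:flat} is a form of the angularly refined bilinear estimate on $\R^2$ of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT08}. Lemma \ref{lem:cross} is an interaction Morawetz estimate in one direction, in the spirit of Planchon and Vega \cite{PV}. The modified energy belongs to the $I$-method \cite{CKSTT02,CKSTT08}, used on surfaces in \cite{Zho,HanG} and combined with short-time estimates on the circle in \cite{SY}. The logarithm in the energy estimate is that of Brezis and Gallou\"et \cite{BG}, and the uniqueness argument is of Yudovich type, as in \cite{BGT04}.

\subsection*{Organisation of the paper}
Section \ref{sec:pre} collects notation and known results. Theorem \ref{thm:rect} is proved in Section \ref{sec:rect} and extended to inhomogeneous waves in Section \ref{sec:win}. Section \ref{sec:uniq} treats uniqueness, and Section \ref{sec:gwp} proves Theorems \ref{thm:def} and \ref{thm:foc}.

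\subsection*{Logical structure}
Sections \ref{sec:uniq} and \ref{sec:gwp} use Section \ref{sec:rect} only through Lemma \ref{lem:win}. Each of them loses one logarithm. In Section \ref{sec:uniq} we iterate over time steps of length $1/\log R$. In Section \ref{sec:gwp} we use the fact that a summable nonnegative sequence $\kappa_n$ satisfies $\liminf n\kappa_n=0$.

\section{Preliminaries}\label{sec:pre}

Implicit constants may depend on $\Sigma$. We write $\jp x=1+|x|$, and $O(M^{-\infty})$ means $O_k(M^{-k})$ for every $k$. Sums over frequencies are dyadic.

\subsection*{Spectral localization}
Fix $\varphi\in C_c^\infty((-4,4))$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. Put $P_{\le L}=\varphi(-\De/L^2)$, $P_1=P_{\le1}$, and $P_L=P_{\le L}-P_{\le L/2}$ for $L\ge2$. We abbreviate $u_L=P_Lu$ and $u_{\le L}=P_{\le L}u$.

The operators $P_{\le L}$ are semiclassical pseudodifferential operators \cite[Section 2]{BGT04}. We use two standard consequences.
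\begin{itemize}
\item Bernstein's inequality $\norm{P_{\le L}f}_{L^q}\les L^{2/p-2/q}\norm f_{L^p}$ holds for $1\le p\le q\le\infty$.
\item Let $\beta$ be a smooth cutoff in a chart where the metric is close to the Euclidean one, and let $\norm f_{L^2}\le1$. If $f$ has frequency $L\geq 2$, then the Euclidean Fourier transform of $\beta f$ is $O(L^{-\infty})$ outside $\{L/3\le|\xi|\le3L\}$, in every polynomially weighted $L^2$ norm. If $f$ has frequency at most $L$, the same holds outside $\{|\xi|\le3L\}$.
\end{itemize}

The next statement is \cite[Lemma 2.6]{BGT05}, summed over eigenspaces using Weyl's law.

\begin{prop}\label{prop:loc}
There is $C_0$ such that, if the frequencies of $f_1,\dots,f_4$ satisfy $M'<M/C_0$, then $|\int_\Sigma f_1\ol{f_2}f_3\ol{f_4}|\les_kM^{-k}\prod_j\norm{f_j}_{L^2}$ for every $k$.
\end{prop}

\subsection*{Quadrilinear forms}
Let $\Pi_\la$ be the projection onto $\ker(\De+\la)$. We set
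\[
\La(q;f_1,\dots,f_4)=\sum_{\la_1,\dots,\la_4}q(\la_1,\dots,\la_4)\int_\Sigma\Pi_{\la_1}f_1\,\ol{\Pi_{\la_2}f_2}\,\Pi_{\la_3}f_3\,\ol{\Pi_{\la_4}f_4}
\]
and $\Omega=\la_1-\la_2+\la_3-\la_4$. We write $\La(q;f)$ when all four arguments equal $f$.

Suppose that $f_i$ and $f_j$ have frequencies $\sim M\gg1$, and that $\rho(\la_i,\la_j)$ satisfies
\begin{equation}\label{eq:rho}
|\partial^\alpha\rho|\les_\alpha AM^{-2|\alpha|}\qquad\text{for }\la_i,\la_j\sim M^2.
\end{equation}
By Fourier inversion, $\rho$ agrees on the relevant spectra with a superposition of the functions $e^{i(r_1\la_i+r_2\la_j)}$ of total mass $O(A)$. All estimates below are invariant under $f\mapsto e^{ir\De}f$. Hence multiplying the symbol by $\rho$ costs a factor $O(A)$.

\subsection*{Local theory and coercivity}

\begin{prop}[{\cite[Section 3]{BGT04}}]\label{prop:LWP}
For $s>1/2$, \eqref{NLS} is locally well-posed in $H^s(\Sigma)$, with an existence time depending only on the $H^s$ norm. Higher regularity persists, and the mass is conserved. For $s\ge1$, so is the energy $\norm{\nabla u}_{L^2}^2+\frac\mu2\norm u_{L^4}^4$.
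\end{prop}

\begin{lem}\label{lem:GN}
For every $\eta>0$ there is $C_\eta$ such that
\[
\tfrac12\norm f_{L^4(\Sigma)}^4\le(1+\eta)\norm Q_{L^2}^{-2}\norm f_{L^2}^2\big(\norm{\nabla f}_{L^2}^2+C_\eta\norm f_{L^2}^2\big).
\]
\end{lem}

\begin{proof}
On $\R^2$ this holds with $\eta=C_\eta=0$ \cite{Wei}. Choose real smooth functions $\beta_j$ with $\sum\beta_j^2=1$, supported in charts where the metric is nearly Euclidean. Then $\norm f_{L^4}^2\le\sum_j\norm{\beta_jf}_{L^4}^2$. Apply the Euclidean inequality to each term. Then use Cauchy--Schwarz and $\sum_j\norm{\nabla(\beta_jf)}_{L^2}^2\le\norm{\nabla f}_{L^2}^2+C\norm f_{L^2}^2$.
\end{proof}

In particular, under the mass conditions of Theorems \ref{thm:def} and \ref{thm:foc}, data in $H^s$ with $s\ge1$ give global solutions.

\section{Proof of Theorem \ref{thm:rect}}\label{sec:rect}

Put $c_1=10^{-4}$. Every point of $\Sigma$ has isothermal coordinates, in which $\De=c(x)\De_0$ and the area element is $dx/c(x)$. Here $\De_0$ is the Euclidean Laplacian. After dilating and shrinking the chart, we extend $c$ to a smooth function on $\R^2$ that is constant near infinity and satisfies $|c-1|\le c_1$. In this section $M$ is large, and
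\[
D=i\partial_t+c(x)\De_0,\qquad r=M^{-1/2},\qquad\Theta=M^{3/2}=M/r=rM^2.
\]

\subsection{Waves and their crossings}
An \emph{$M$-wave} is a smooth function $W$ on $\R\times\R^2$ that vanishes outside a time interval of length $O(1/M)$ and satisfies
\[
\norm{\partial_x^\alpha D^kW}_{L^\infty L^2}\les_{\alpha,k}M^{|\alpha|+k}\qquad\text{for all }\alpha,k.
\]
It is \emph{centred at} $\xi_0$ if $|\xi_0|\le6M$ and its spatial Fourier support lies in $B(\xi_0,c_1M)$.

The commutator $[D,\partial_x^\alpha]$ is a spatial operator of order $|\alpha|+1$. Hence the functions
\[
W^{\alpha,k}=M^{-|\alpha|-k}\partial_x^\alpha D^kW
\]
are again $M$-waves. If $W$ is centred at $\xi_0$, their Fourier transforms are $O(M^{-\infty})$ outside $B(\xi_0,2c_1M)$, because $c$ is smooth.

Moreover, all derivatives of $c(x)-c(x-z/M)$ are $O(|z|/M)$. So $W(t,x-z/M)$ is an $M$-wave with constants that are polynomial in $|z|$. Averaging in $z$ shows that Fourier multipliers $p(\xi/M)$ with $p\in C_c^\infty$ preserve $M$-waves.

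\begin{lem}\label{lem:cross}
Let $W,W'$ be $M$-waves whose Fourier transforms are $O(M^{-\infty})$ in $L^\infty L^2$ outside $B(\xi_0,2c_1M)$ and $B(\xi_0',2c_1M)$, respectively. Assume $|\xi_0|,|\xi_0'|\le6M$ and $\xi_0-\xi_0'=(a,0)$ with $a\ge M/50$. Then, uniformly in $h,z\in\R$,
\[
\int_\R\iint_{|x_1-y_1-z|\le r}|W(t,x)|^2|W'(t+h,y)|^2\,dx\,dy\,dt\les r/M.
\]
\end{lem}

\begin{proof}
Time translates of $M$-waves are $M$-waves, so we may take $h=0$. After a smooth projection, we may assume that the Fourier supports lie in the concentric balls of radius $3c_1M$.

Choose a real Schwartz function $\phi$ with $\phi\ge1$ on $[-1,1]$ and $\widehat\phi$ supported in $[-1,1]$. Let $b(y)=\int_{-\infty}^y\phi((y'-z)/r)^2dy'$, so that $0\le b\les r$. Define
\[
\mathcal I(t)=\iint b(x_1-y_1)\frac{|W(t,x)|^2}{c(x)}\frac{|W'(t,y)|^2}{c(y)}\,dx\,dy
\]
and $G=\phi((x_1-y_1-z)/r)W(t,x)W'(t,y)$. We have
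\[
\partial_t(|W|^2/c)=-2\operatorname{div}\Im(\ol W\nabla W)+2c^{-1}\Im(\ol WDW).
\]
Since $\phi$ is real, it follows that
\[
\mathcal I'=2\iint\Big(\frac{\Im(\ol G\partial_{x_1}G)}{c(y)}-\frac{\Im(\ol G\partial_{y_1}G)}{c(x)}\Big)dx\,dy+O\big(r\norm{DW}_{L^2}+r\norm{DW'}_{L^2}\big).
\]
The Fourier support of $G$ lies in $B(\xi_0,4c_1M)\times B(\xi_0',4c_1M)$. With $c$ replaced by $1$, the double integral is therefore at least $(a-8c_1M)\norm G_{L^2}^2$, by Plancherel. This replacement causes an error of at most $28c_1M\norm G_{L^2}^2$. So the double integral is $\gtrsim M\norm G_{L^2}^2$. Integrating in $t$ gives $M\int\norm G_{L^2}^2dt\les r$.
\end{proof}

\subsection{Decomposition into cells}
Cells $\kappa$ are indexed by points $(t_\kappa,x_\kappa)\in\Theta^{-1}\Z\times r\Z^2$. Choose a real Schwartz function $\zeta$ on $\R^3$ with Fourier support in the unit ball and $\int\zeta^4=1$. Put
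\[
\zeta_\kappa=\zeta\big(\Theta(t-t_\kappa),(x-x_\kappa)/r\big),\qquad w_\kappa=\big(1+\Theta|t-t_\kappa|+|x-x_\kappa|/r\big)^{-10}.
\]
Poisson summation gives $\sum_\kappa\zeta_\kappa^4=1$. We also set
\[
D_\kappa=i\partial_t+c(x_\kappa)\De_0,\qquad\nu_\kappa(W)^2=\sum_{|\alpha|\le8,\ k\le4}\int_{\R\times\R^2}w_\kappa|W^{\alpha,k}|^2.
\]
For an $M$-wave it is immediate that
\begin{equation}\label{eq:nu}
\nu_\kappa(W)^2\les\Theta^{-1},\qquad\sum_\kappa\nu_\kappa(W)^2\les M^{-1}.
\end{equation}

\begin{lem}\label{lem:cells}
Let $W$ and $W'$ be $M$-waves.
\begin{enumerate}
\item For $0\le j\le4$ we have $\norm{D_\kappa^j(\zeta_\kappa W)}_{L^2_{t,x}}\les\Theta^j\nu_\kappa(W)$.
\item If $W$ and $W'$ are centred at points at distance at least $M/50$, then
\[
\sum_\kappa\nu_\kappa(W)^2\nu_\kappa(W')^2\les\Theta^{-2}.
\]
If, in addition, $\ell\le M$ and $\norm{\partial_x^\alpha D^kW'}_{L^\infty L^2}\les_{\alpha,k}\ell^{|\alpha|}M^k$ for all $\alpha,k$, then the bound improves to $\Theta^{-2}\min\{1,r\ell\}$.
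\end{enumerate}
\end{lem}

\begin{proof}
(1) Call $\gamma$ \emph{adapted} if it is a Schwartz function of $(\Theta(t-t_\kappa),(x-x_\kappa)/r)$ with uniform bounds. For $V=W^{\alpha,k}$,
\[
D_\kappa(\gamma V)=\gamma DV+(D_\kappa\gamma)V+2c(x_\kappa)\nabla\gamma\cdot\nabla V+\gamma\,(c(x_\kappa)-c)\De_0V.
\]
If $\gamma$ is adapted, then so are $\Theta^{-1}D_\kappa\gamma$, $r\nabla\gamma$ and $r^{-1}(c(x_\kappa)-c)\gamma$. Recall that $M/r=rM^2=\Theta$. The right side is thus $\Theta$ times a finite sum of terms $\gamma'W^{\alpha',k'}$, with $\gamma'$ adapted, $|\alpha'|\le|\alpha|+2$ and $k'\le k+1$. Now iterate.

(2) Rotate the coordinates so that the difference of the centres points in the $x_1$ direction. We have
\[
\sum_\kappa w_\kappa(t,x)w_\kappa(t+h,y)\les\jp{\Theta h}^{-2}\Big\langle\frac{x_1-y_1}r\Big\rangle^{-2}\Big\langle\frac{x_2-y_2}r\Big\rangle^{-2}.
\]
Drop the last factor. Apply Lemma \ref{lem:cross} to each pair $W^{\alpha,k}$, $W'^{\alpha',k'}$, with $z\in r\Z$. Summing in $z$ and integrating in $h$ gives $\Theta^{-1}r/M=\Theta^{-2}$.

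For the improvement, keep the last factor and let $V=W'^{\alpha',k'}$. The one-dimensional Sobolev inequality gives
\[
\int\Big\langle\frac{x_2-y_2}r\Big\rangle^{-2}|V|^2dy_2\les r\ell\int\big(|V|^2+|\ell^{-1}\partial_{y_2}V|^2\big)dy_2.
\]
By the additional hypothesis, Lemma \ref{lem:cross} applies to both $V$ and $\ell^{-1}\partial_{y_2}V$.
\end{proof}

\subsection{Rectangles in a single cell}
In this section $\Omega$ also denotes $|\xi_1|^2-|\xi_2|^2+|\xi_3|^2-|\xi_4|^2$. If $\xi_1+\xi_3=\xi_2+\xi_4$, then
\begin{equation}\label{eq:par}
\Omega=-2(\xi_1-\xi_4)\cdot(\xi_3-\xi_4)=\tfrac12\big(|\xi_1-\xi_3|^2-|\xi_2-\xi_4|^2\big).
\end{equation}
So a nearly resonant parallelogram has nearly perpendicular sides and nearly equal diagonals.

\begin{lem}\label{lem:flat}
Let $v_j=e^{ita\De_0}g_j$ on $\R^2$, with $1/2\le a\le2$ and $\widehat{g_j}$ supported in $S_j\subset B(0,6M)$. Assume that
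\begin{itemize}
\item $\operatorname{dist}(S_1,S_3)\gtrsim M$ and $\operatorname{dist}(S_2,S_4)\gtrsim M$;
\item $S_4\subset B(0,5\ell_*)$;
\item $|\xi_1||\xi_3|\gtrsim ML$ on $S_1\times S_3$.
\end{itemize}
Then, for every $\sigma\in\R$,
\[
\Big|\int_{\R\times\R^2}e^{it\sigma}v_1\ol{v_2}v_3\ol{v_4}\Big|\les\Big(\frac{\ell_*}M\Big)^{1/2}\Big(\frac{\ell_*+|\sigma|/M}L\Big)^{1/2}\prod_j\norm{g_j}_{L^2}.
\]
\end{lem}

\begin{proof}
Consider two free waves with Fourier supports $S,S'$ at distance $\gtrsim M$. Suppose that $S\cap(\xi-S')$ has diameter $O(d)$ for every $\xi$. Then
\begin{equation}\label{eq:bil}
\norm{vv'}_{L^2(\R\times\R^2)}^2\les(d/M)\norm g_{L^2}^2\norm{g'}_{L^2}^2.
\end{equation}
This follows from Plancherel and Cauchy--Schwarz. Indeed, the level sets of $\xi'\mapsto|\xi'|^2+|\xi-\xi'|^2$ are circles, their length inside $S\cap(\xi-S')$ is $O(d)$, and the gradient there is $\gtrsim M$. In particular, $\norm{v_2v_4}_{L^2}^2\les(\ell_*/M)\norm{g_2}_{L^2}^2\norm{g_4}_{L^2}^2$.

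Let $\theta=\min\{1,(\ell_*+|\sigma|/M)/L\}$. Only frequencies with $|\Omega|\les|\sigma|$ contribute. For these, \eqref{eq:par} gives $|\xi_1\cdot\xi_3|\les|\sigma|+M\ell_*$, so that $|\cos\angle(\xi_1,\xi_3)|\les\theta$.

Split $g_1$ and $g_3$ into sectors of aperture $\theta$. Each sector interacts only with the $O(1)$ sectors that are perpendicular to it up to $O(\theta)$. For such a pair, fix $\xi_1+\xi_3$. Then the components of $\xi_3$ along and across the first sector both lie in intervals of length $O(\theta M)$. So \eqref{eq:bil} applies with $d=\theta M$. Cauchy--Schwarz over the sectors completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rect}]
Normalize $\norm{f_j}_{L^2}=1$. If $M\les1$, $L\le M^{3/4}$ or $\ell\ge c_1M/4$, then \eqref{eq:rect} follows from Proposition \ref{prop:Hani}. We exclude these cases. By symmetry and complex conjugation, we may assume $N_4=\ell$. Since the quadruple is balanced, $N_1N_3\gtrsim ML$.

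A partition of unity reduces the left side of \eqref{eq:rect} to integrals
\begin{equation}\label{eq:chart}
\int_{\R\times\R^2}e^{it\tau}W_1\ol{W_2}W_3\ol{W_4},\qquad W_j=\chi_j(Mt)\beta_j(x)u_j,
\end{equation}
with fixed smooth cutoffs $\chi_j,\beta_j$. In the chart we have $Du_j=0$. Elliptic regularity and induction on $k$ give $\norm{\partial_x^\alpha D^kW_j}_{L^\infty L^2}\les N_j^{|\alpha|}M^k$.

After changing $W_j$ and all its derivatives by $O(M^{-\infty})$, we may assume that $\widehat{W_j}$ is supported in $\{N_j/4\le|\xi|\le4N_j\}$ for $j\le3$, and in $\{|\xi|\le4\ell_*\}$ for $j=4$. Then $W_4$ is centred at $0$. We split each of $W_1,W_2,W_3$ into $O(1)$ centred $M$-waves and consider one of the resulting terms.

Insert $1=\sum_\kappa\zeta_\kappa^4$ into \eqref{eq:chart}. Multiplication by $\zeta_\kappa$ enlarges spatial Fourier supports by at most $M^{1/2}$. Taking the Fourier transform in time, we write
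\[
\zeta_\kappa W_j=\int_\R e^{it\sigma}e^{itc(x_\kappa)\De_0}g_{j,\kappa,\sigma}\,d\sigma.
\]
Lemma \ref{lem:cells}(1), Plancherel and Cauchy--Schwarz give
\begin{equation}\label{eq:foliate}
\int\jp{\sigma/\Theta}^3\norm{g_{j,\kappa,\sigma}}_{L^2}\,d\sigma\les\Theta^{1/2}\nu_\kappa(W_j).
\end{equation}

Consider first the part where some $|\sigma_j|>10^{-5}M^2$. There \eqref{eq:foliate} gains a factor $M^{-3/2}$. By the $L^4$ Strichartz estimate on $\R^2$ and \eqref{eq:nu}, this part is
\[
\les M^{-3/2}\Theta^2\sum_\kappa\prod_j\nu_\kappa(W_j)\les M^{-3/2}\Theta^2\Theta^{-1}M^{-1}=M^{-1}.
\]
This is acceptable, since the right side of \eqref{eq:rect} is at least $M^{-3/4}$.

In the remaining part, only parallelograms with $|\Omega|\le10^{-4}M^2$ contribute. One of their vertices has modulus at least $M/5$, while $|\xi_4|\le2c_1M$. So the longer diagonal has length at least $M/10$. By \eqref{eq:par}, the other has length at least $M/20$. Hence this part vanishes unless the centres of $W_1,W_3$ are at least $M/50$ apart, and likewise for $W_2,W_4$.

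In that case we apply Lemma \ref{lem:flat} with $\sigma=\tau+\sigma_1-\sigma_2+\sigma_3-\sigma_4$. Since $|\tau|\le\Theta\le M\ell_*$, we have $\ell_*+|\sigma|/M\les\ell_*\prod_j\jp{\sigma_j/\Theta}$. Using \eqref{eq:foliate}, Cauchy--Schwarz in $\kappa$, and Lemma \ref{lem:cells}(2) for both diagonals, we obtain the bound
\[
\frac{\ell_*}{(ML)^{1/2}}\,\Theta^2\sum_\kappa\prod_j\nu_\kappa(W_j)\les\frac{\ell_*}{(ML)^{1/2}}\min\{1,r\ell\}^{1/2}.
\]
Finally, $\min\{1,r\ell\}=\ell/\ell_*$, which gives \eqref{eq:rect}.
\end{proof}

\section{Estimates on short time intervals}\label{sec:win}

We return to $\Sigma$ and put $\cD=i\partial_t+\De$. For an interval with $|I|\le4/M$, let
\[
\norm u_{X_M(I)}=\norm u_{L^\infty(I;L^2)}+M^{-1/2}\norm{\cD u}_{L^2(I\times\Sigma)}.
\]
This norm controls $\norm{\cD u}_{L^1(I;L^2)}$. If $|I|=4/M$, then
\begin{equation}\label{eq:Xavg}
\norm u_{X_M(I)}^2\les M\int_I\big(\norm u_{L^2}^2+M^{-2}\norm{\cD u}_{L^2}^2\big)dt.
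\end{equation}

Fix a nonnegative $\chi\in C_c^\infty((-1,1))$ with $\sum_k\chi(\cdot-k)=1$. Put $\chi_k(t)=\chi(Mt-k)$ and $I_k=[\frac{k-2}M,\frac{k+2}M]$. Given a compact interval $J$, call $k$ \emph{interior} if $I_k\subset J$. There are $O(M|J|)$ interior indices. The function $1_J-\sum_{k\text{ interior}}\chi_k$ is bounded by $1$. It is supported in two subintervals of $J$ of length at most $4/M$, which we call the \emph{end intervals}.

\begin{lem}\label{lem:win}
Let $u_1(t),\dots,u_4(t)$ have a fixed balanced quadruple of frequencies. If $|I|\le4/M$, then
\begin{equation}\label{eq:W1}
\int_I|\La(1;u_1,\dots,u_4)|\,dt\les\frac{(L\ell)^{1/2}}M\prod_j\norm{u_j}_{X_M(I)}.
\end{equation}
Moreover,
\begin{align}
\Big|\int\chi_k\La(1;u_1,\dots,u_4)\,dt\Big|&\les\Big(\frac{\ell\,\ell_*}{ML}\Big)^{1/2}\prod_j\norm{u_j}_{X_M(I_k)},\label{eq:W2}\\
\Big|\int\chi_k\La(\Omega;u_1,\dots,u_4)\,dt\Big|&\les L\ell\prod_j\norm{u_j}_{X_M(I_k)}.\label{eq:W3}
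\end{align}
\end{lem}

\begin{proof}
By Duhamel's formula and Minkowski's inequality, Proposition \ref{prop:Hani} extends to functions in $X_M(I)$. Pairing the frequency $M$ with $\ell$, and $M'$ with $L$, gives \eqref{eq:W1}.

For \eqref{eq:W2}, multiply $u_j$ by a cutoff adapted to $I_k$ that equals $1$ on the support of $\chi_k$. Write the product as $\int e^{it\tau}e^{it\De}g_j(\tau)\,d\tau$. By Plancherel,
\[
\int\jp{\tau/M}^2\norm{g_j(\tau)}_{L^2}^2\,d\tau\les M^{-1}\norm{u_j}_{X_M(I_k)}^2.
\]
Thus $\int\norm{g_j}_{L^2}d\tau\les\norm{u_j}_{X_M(I_k)}$, and the integral over $|\tau|>M^{3/2}/4$ gains a factor $M^{-1/4}$. Where all $|\tau_j|\le M^{3/2}/4$, apply Theorem \ref{thm:rect}. Elsewhere apply Proposition \ref{prop:Hani}, noting that $M^{-1/4}(L\ell)^{1/2}/M\le(\ell\ell_*/(ML))^{1/2}$.

For \eqref{eq:W3}, we use the identity
\[
\La(\Omega;u_1,\dots,u_4)=i\frac d{dt}\La(1;u_1,\dots,u_4)+\sum_j(-1)^j\La(1;\dots,\cD u_j,\dots).
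\]
Integrate the first term by parts. In every resulting term, estimate the two lowest frequencies in $L^\infty_x$ by Bernstein's inequality, and the other two in $L^2_x$.
\end{proof}

\section{Uniqueness in $H^{1/2}$}\label{sec:uniq}

Write $F(u)=|u|^2u$. Since $H^{1/2}\subset L^4$, the equation makes sense for $u\in L^\infty H^{1/2}$, and such solutions are continuous in $L^2$.

\begin{prop}\label{prop:uniq}
For every $B>0$ there are $T_1,C>0$ with the following property. If $T\le T_1$ and $u,u'$ solve \eqref{NLS} with norms at most $B$ in $L^\infty([0,T];H^{1/2})$, then
\[
\sup_{0\le t\le T}\norm{u(t)-u'(t)}_{L^2}\le C\norm{u(0)-u'(0)}_{L^2}^{1/2}.
\]
\end{prop}

\begin{proof}
Constants may depend on $B$. Let $d=u-u'$, so that $F(u)-F(u')=(|u|^2+|u'|^2)d+uu'\ol d$. Regularizing by $P_{\le R}$ and passing to the limit in $L^4$ gives
\begin{equation}\label{eq:diff}
\frac d{dt}\norm d_{L^2}^2=2\mu\Im\La(1;u,d,u',d).
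\end{equation}
Fix $J=[t_0,t_1]\subset[0,T]$ with $|J|\le1$, and let $\delta=\sup_J\norm d_{L^2}$. Bernstein's inequality gives $\norm{P_LF(u)}_{L^2}\les L^{1/2}$ and $\norm{P_L(F(u)-F(u'))}_{L^2}\les L\delta$. Hence, for $L\le M$ and $I\subset J$ with $|I|\le4/M$,
\begin{equation}\label{eq:Xdiff}
\norm{u_L}_{X_M(I)}+\norm{u'_L}_{X_M(I)}\les L^{-1/2},\qquad\norm{d_L}_{X_M(I)}\les\min\{\delta,L^{-1/2}\}.
\end{equation}

Integrate \eqref{eq:diff} over $J$ and decompose each factor dyadically. Let $1\ll M_0\le R$. Three groups of terms are easily bounded.
\begin{itemize}
\item The terms with $M\le M_0$ contribute $O(|J|M_0\delta^2)$, by Bernstein's inequality.
\item The unbalanced terms with $M>M_0$ contribute $O(|J|\delta^2)$, by Proposition \ref{prop:loc}.
\item The balanced terms with $M>R$ contribute $O(\sum_{M>R}M^{-1}\log^2M)=O(R^{-1/2})$. Here we use \eqref{eq:W1} and bound each factor by the inverse square root of its frequency.
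\end{itemize}

Now fix $M_0<M\le R$, and bound both factors $d$ by $\delta$. By \eqref{eq:W1}, the end intervals contribute $O(\delta^2M^{-1}\log^2M)$. We claim that the interior indices contribute $O(|J|\delta^2)$. In each of the following cases we give the bound for fixed $L,\ell$, divided by $|J|\delta^2$.
\begin{enumerate}
\item The two highest frequencies belong to $u$ and $u'$. Then \eqref{eq:W1} gives $(L\ell)^{1/2}/M$.
\item Exactly one of the two highest belongs to $d$, and so does $\ell$. Then \eqref{eq:W1} gives $(\ell/M)^{1/2}$.
\item Exactly one of the two highest belongs to $d$, and so does $L$. Then \eqref{eq:W1} and \eqref{eq:W2} give
\[
\min\{(L/M)^{1/2},(\ell_*/L)^{1/2}\}\le(L/M)^{1/4}(\ell_*/M)^{1/8}.
\]
\item Both highest frequencies belong to $d$. Write $1=(\la_1+\la_3-\Omega)/(\la_2+\la_4)$. The function $1/(\la_2+\la_4)$ satisfies \eqref{eq:rho} with $A=M^{-2}$. So \eqref{eq:W2} and \eqref{eq:W3} give $(L/M)(\ell_*/M)^{1/2}+(L\ell)^{1/2}/M$.
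\end{enumerate}
Each of these bounds has sum $O(1)$ over $\ell\le L\le M$, which proves the claim.

The same estimates apply to every initial segment of $J$. Summing over $M$, we find
\[
\delta^2\le\norm{d(t_0)}_{L^2}^2+C\big(|J|M_0+M_0^{-1/2}+|J|\log R\big)\delta^2+CR^{-1/2}.
\]
Fix $M_0$ large and then $c>0$ small. For large $R$ and $|J|\le c/\log R$, this gives $\delta^2\le2\norm{d(t_0)}_{L^2}^2+CR^{-1/2}$. We iterate at most $1+T_1(\log R)/c$ times. If $T_1$ is small, we obtain
\[
\sup_{[0,T]}\norm d_{L^2}^2\les R^{1/4}\big(\norm{d(0)}_{L^2}^2+R^{-1/2}\big).
\]
Take $R\sim\norm{d(0)}_{L^2}^{-4}$ if $d(0)$ is small and nonzero, and let $R\to\infty$ if $d(0)=0$. In the remaining case the assertion is trivial.
\end{proof}

\section{Global well-posedness of \eqref{NLS}}\label{sec:gwp}

Throughout this section $\norm{u_0}_{L^2}\le E$, where $E<\norm Q_{L^2}$ if $\mu=-1$. Constants may depend on $E$ and on the exponent $\sigma$ below, but not on $N$.

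\subsection{The modified energies}
Let $\sigma_0=9/20$. For $\sigma\in[\sigma_0,1)$, choose a smooth function $\tilde m_\sigma$, positive on $(0,\infty)$, with $\tilde m_\sigma(x)=x$ for $x\le4$ and $\tilde m_\sigma(x)=x^\sigma$ for $x\ge8$. For a large dyadic $N$, put $m_\sigma(\la)=N^2\tilde m_\sigma(\la/N^2)$ and
\[
A_\sigma(u)=1+\int_\Sigma\ol u\,m_\sigma(-\De)u,\qquad\cE_\sigma(u)=A_\sigma(u)+\frac\mu2\norm{u_{\le N}}_{L^4}^4.
\]
Since $\norm{\nabla u_{\le N}}_{L^2}^2\le A_\sigma(u)$, Lemma \ref{lem:GN} gives a constant $C_1\ge1$ such that
\begin{equation}\label{eq:coer}
C_1^{-1}A_\sigma(u)-C_1\le\cE_\sigma(u)\le C_1A_\sigma(u).
\end{equation}
The small parameter will be
\[
\ve_N(u)=N^{-1}\big(A_{\sigma_0}(u)\log N+A_{1/2}(u)\big).
\]
The logarithm multiplies only the weaker of the two quantities. This is why we need two weights.

\begin{lem}\label{lem:good}
For every $u_0\in H^{1/2}$ we have $\liminf_{N\to\infty}\ve_N(u_0)=0$.
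\end{lem}

\begin{proof}
We have $m_{1/2}(\la)/N\les\la^{1/2}$, and the left side tends to $0$ as $N\to\infty$. So $A_{1/2}(u_0)/N\to0$ by dominated convergence.

Since $\sigma_0<1/2$, we have $\sum_Nm_{\sigma_0}(\la)/N\les\jp\la^{1/2}$. Hence $\sum_NA_{\sigma_0}(u_0)/N<\infty$. On the other hand, $\sum_{N\ge2}1/\log N=\infty$. Therefore $\liminf_NA_{\sigma_0}(u_0)(\log N)/N=0$.
\end{proof}

For $M\ge N$, put $\omega_M=M^{-1}\norm{u_{\le M}}_{H^1}+\norm{u-u_{\le M}}_{L^2}$. Then
\[
\omega_M\les M^{-1}\norm{u_{\le N}}_{H^1}+\sum_{L>N}\min\{1,L/M\}\norm{u_L}_{L^2}.
\]
Since $0<\sigma<1$, Schur's test gives
\begin{equation}\label{eq:omega}
\sum_{M\ge N}m_\sigma(M^2)\,\omega_M^2\les A_\sigma(u).
\end{equation}

\begin{lem}\label{lem:F}
Assume $\norm u_{L^2}\le E$ and $\ve_N(u)\le\ve\le1$. Then, for $M\ge N$,
\[
\norm{u_{\le M}}_{L^\infty}^2\les\ve M,\qquad\norm{P_{\le2M}F(u)}_{L^2}\les M,\qquad\norm{P_{\le2M}F(u)}_{H^1}\les M^2\omega_M.
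\]
\end{lem}

\begin{proof}
Let $v=u_{\le M}$ and $w=u-v$. By Bernstein's inequality and Cauchy--Schwarz,
\[
\norm v_{L^\infty}\les\sum_{L\le2M}L\norm{u_L}_{L^2}\les(A_{\sigma_0}\log N)^{1/2}+(MA_{1/2}/N)^{1/2}\les(\ve M)^{1/2}.
\]
Hence $\norm{F(v)}_{H^j}\les M\norm v_{H^j}$ for $j=0,1$.

Next, $|F(u)-F(v)|\les|v|^2|w|+|w|^3$. We also have $\norm w_{L^3}^3\le\norm w_{L^2}\norm w_{L^4}^2\les\norm w_{L^2}$, because $\norm w_{H^{1/2}}^2\les\ve$. The operator $P_{\le2M}$ is bounded on $L^2$ and has norm $O(M)$ from $L^1$ to $L^2$. Thus $\norm{P_{\le2M}(F(u)-F(v))}_{L^2}\les M\norm w_{L^2}$. Both remaining claims follow.
\end{proof}

\subsection{Almost conservation}

\begin{prop}\label{prop:ac}
Let $\sigma\in[\sigma_0,1)$ and let $N$ be large. Let $u$ be a smooth solution with $\ve_N(u(t))\le\ve\le1$ on $[0,T]$. Then
\[
|\cE_\sigma(u(T))-\cE_\sigma(u(0))|\les\big(\ve^{1/2}T+N^{-1/2}\big)\sup_{0\le t\le T}A_\sigma(u(t)).
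\]
\end{prop}

\begin{proof}
Write $m=m_\sigma$ and $A=\sup_tA_\sigma(u(t))$. Put $v=u_{\le N}$, $w=u-v$ and
\[
\Psi=m(\la_1)-m(\la_2)+m(\la_3)-m(\la_4).
\]
Differentiate $\cE_\sigma$ and symmetrize. Since $\int P_{\le N}F(v)\cdot\ol{F(v)}$ is real, we get
\begin{equation}\label{eq:dE}
\frac d{dt}\cE_\sigma(u)=\frac{i\mu}2\big(\La(\Psi;u)-\La(\Omega;v)\big)+2\Im\int_\Sigma\big(F(u)-F(v)\big)\ol{P_{\le N}F(v)}.
\end{equation}

\emph{Step 1: the sextic term.} We have $\norm v_{L^\infty}^2\les\ve N$, $\norm v_{H^1}^2\les A$ and $\norm w_{L^2}^2\les A/N^2$. The terms linear in $w$ are
\[
\les\norm w_{H^{-1}}\norm v_{L^\infty}^4\norm v_{H^1}\les\ve^2A.
\]
The terms quadratic in $w$ are $\les\norm v_{L^\infty}^4\norm w_{L^2}^2\les\ve^2A$. For the cubic term we use
\[
\norm w_{L^3}^3\les\norm w_{H^{1/3}}^3\les\norm w_{H^{1/4}}^2\norm w_{H^{1/2}}\les N^{-3/2}A\,\ve^{1/2}.
\]
After multiplication by $\norm v_{L^\infty}^3$, this is again $O(\ve^2A)$.

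\emph{Step 2: reductions for the quartic terms.} Decompose each $u$ dyadically. The terms with $M<N$ cancel, because there $\Psi=\Omega$ and $P_{\le N}$ acts as the identity. By Proposition \ref{prop:loc}, the unbalanced terms contribute $O(T/N)$. This is $O(\ve TA)$, since $\ve\ge1/N$ and $A\ge1$. In $\La(\Omega;v)$, only $M\le2N$ occurs.

Fix $M\ge N$ and an interior index $k$ for $[0,T]$. Let $Y_L=\norm{u_L}_{X_M(I_k)}$ for $L\le M$. Recall that $\cD u_L=\mu P_LF(u)$. We apply Lemma \ref{lem:F} at the scales $M$, $N$ and $L$, together with \eqref{eq:Xavg} and \eqref{eq:omega}. This yields
\begin{equation}\label{eq:Y}
Y_L\les1,\qquad\sum_{L\le N}L^2Y_L^2\les\frac{\ve N}{\log N},\qquad\sum_{N<L\le M}LY_L^2\les\ve,
\end{equation}
and
\begin{equation}\label{eq:Ytop}
Y_MY_{M'}\les M\int_{I_k}\omega_M^2\,dt.
\end{equation}
From \eqref{eq:Y} we deduce that, for $L_1\le M$,
\begin{equation}\label{eq:sums}
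\sum_{L\le L_1}LY_L\les\big(\ve\max\{N,L_1\}\big)^{1/2},\qquad\sum_{L\le M}L^{1/2}Y_L\les N^{1/4}+\log M.
\end{equation}

On an end interval we take suprema in time instead of averages. The second bound in \eqref{eq:sums} still holds, since it uses only the termwise consequences of \eqref{eq:Y}. Also $m(M^2)Y_MY_{M'}\les A$ there. Each of $\Psi$ and $\Omega$ is a sum of one-variable multipliers of size $O(m(M^2))$ in the terms where it occurs. By \eqref{eq:W1}, the end intervals contribute in total
\[
\les A\sum_{M\ge N}M^{-1}(N^{1/4}+\log M)^2\les AN^{-1/2}.
\]

\emph{Step 3: splitting the symbol.} Let $i,j$ be the positions of the two highest frequencies. Define
\[
\rho=\frac{m(\la_i)-m(\la_j)}{\la_i-\la_j}\quad\text{if $i-j$ is odd},\qquad\rho=\frac{m(\la_i)+m(\la_j)}{\la_i+\la_j}\quad\text{if $i-j$ is even}.
\]
In both cases $\rho$ satisfies \eqref{eq:rho} with constant $m(M^2)/M^2$, and
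\begin{equation}\label{eq:split}
\Psi=\rho\,\Omega+\sum_{l\ne i,j}(-1)^{l+1}\big(m(\la_l)-\rho\la_l\big).
\end{equation}

By \eqref{eq:W3}, \eqref{eq:Ytop} and \eqref{eq:sums}, the term $\rho\,\Omega$ contributes on $I_k$ at most
\begin{equation}\label{eq:partB}
C\frac{m(M^2)}{M^2}Y_MY_{M'}\Big(\sum_{L\le M}LY_L\Big)^2\les\ve\,m(M^2)\int_{I_k}\omega_M^2\,dt.
\end{equation}
The same bound holds for $\La(\Omega;v)$, since $m(M^2)\sim M^2$ for $M\le2N$.

The other terms in \eqref{eq:split} have size $O(m(L^2))$, because $m(M^2)/M^2\les m(L^2)/L^2$. By \eqref{eq:W2}, they contribute $O(Y_MY_{M'}S)$, where
\[
S=\sum_{\ell\le L\le M}m(L^2)\,Y_LY_\ell\Big(\frac{\ell\,\ell_*}{ML}\Big)^{1/2}.
\]

\emph{Step 4: the estimate of $S$.} Since $\ell_*\le M^{1/2}+\ell$, the bounds \eqref{eq:sums} give
\[
M^{-1/2}\sum_{\ell\le L}(\ell\ell_*)^{1/2}Y_\ell\les\frac{N^{1/4}+\log M}{M^{1/4}}+\Big(\frac{N+L}M\Big)^{1/2}\les\Big(\frac NM\Big)^{1/5}+\Big(\frac LM\Big)^{1/2}.
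\]
By \eqref{eq:Y}, we have $m(L^2)Y_LL^{-1/2}\les\ve^{1/2}b_L$, where
\[
b_L=(NL)^{1/2}\quad(L\le N),\qquad b_L=N(L/N)^{2\sigma-1}\quad(L\ge N).
\]
Note that $b_M\sim m(M^2)/M$. Since $2\sigma-1\ge-1/10$,
\[
\sum_{L\le M}b_L\les b_M\Big(\frac MN\Big)^{1/10}\log\frac{2M}N,\qquad\sum_{L\le M}b_L\Big(\frac LM\Big)^{1/2}\les b_M.
\]
Hence $S\les\ve^{1/2}m(M^2)/M$.

Together with \eqref{eq:Ytop} and \eqref{eq:partB}, this bounds the contribution of $M$ and $k$ by
\[
C\ve^{1/2}m(M^2)\int_{I_k}\omega_M^2\,dt.
\]
The intervals $I_k$ have bounded overlap. Summing over $k$ and $M$ and using \eqref{eq:omega} gives $O(\ve^{1/2}TA)$, as required.
\end{proof}

\subsection{Proof of Theorems \ref{thm:def} and \ref{thm:foc}}

\begin{prop}\label{prop:apriori}
Let $1/2\le s<1$. There are $c,C,N_0>0$, depending only on $\Sigma$, $E$ and $s$, with the following property. If $u$ is a smooth solution, $N\ge N_0$ and $\ve_N(u(0))\le c(1+T)^{-2}$, then
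\[
\sup_{|t|\le T}A_\sigma(u(t))\le CA_\sigma(u(0))\qquad\text{for }\sigma\in\{\sigma_0,1/2,s\}.
\]
\end{prop}

\begin{proof}
Let $\ve=8C_1^2\ve_N(u(0))$. Suppose that $\ve_N(u(t))\le\ve$ on $[0,T']\subset[0,T]$. Take $c$ small and $N_0$ large. Then Proposition \ref{prop:ac} shows that $\cE_\sigma$ varies on $[0,T']$ by at most $(2C_1)^{-1}\sup_{[0,T']}A_\sigma$, for all three values of $\sigma$.

By \eqref{eq:coer} and $A_\sigma\ge1$, we obtain $\sup_{[0,T']}A_\sigma\le4C_1^2A_\sigma(u(0))$. In particular, $\ve_N(u(t))\le\ve/2$ on $[0,T']$. By continuity we may take $T'=T$. Negative times follow by time reversal.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:def} and \ref{thm:foc}]
Uniqueness in $L^\infty_{\rm loc}H^{1/2}$ follows by iterating Proposition \ref{prop:uniq}. For $s\ge1$, existence and continuous dependence follow from Proposition \ref{prop:LWP} and Lemma \ref{lem:GN}.

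For $1/2\le s<1$, let $u^n$ be the global smooth solution with datum $P_{\le n}u_0$. The projection $P_{\le n}$ increases neither the mass nor any $A_\sigma$. Fix $T>0$.

Suppose first that $1/2<s<1$. Then $A_\sigma(u_0)\les_{u_0}N^{2-2s}$ for $\sigma\le s$, and so $\ve_N(u_0)\les_{u_0}N^{1-2s}\log N$. Proposition \ref{prop:apriori} therefore applies with $N\sim_{u_0,\eta}(1+T)^{2/(2s-1)+\eta}$. It gives
\[
\sup_{|t|\le T}\norm{u^n(t)}_{H^s}^2\les\sup_{|t|\le T}A_s(u^n(t))\les_{u_0}N^{2-2s},
\]
uniformly in $n$. Proposition \ref{prop:LWP} now yields global well-posedness and \eqref{eq:growth}.

Now let $s=1/2$. By Lemma \ref{lem:good}, there is a sequence $N_j\to\infty$ with $\ve_{N_j}(u_0)\to0$. For large $j$, Proposition \ref{prop:apriori} applies with $N=N_j$. One fixed $j$ bounds $u^n$ in $L^\infty([-T,T];H^{1/2})$, uniformly in $n$. By Proposition \ref{prop:uniq}, the sequence $u^n$ is Cauchy in $C([-T,T];L^2)$. Moreover, for all large $j$,
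\begin{equation}\label{eq:tail}
\sup_n\sup_{|t|\le T}\norm{(1-P_{\le N_j})u^n(t)}_{H^{1/2}}^2\les N_j^{-1}\sup_n\sup_{|t|\le T}A_{1/2}(u^n(t))\les\ve_{N_j}(u_0),
\end{equation}
where $A_{1/2}$ is formed with $N=N_j$. Hence $u^n$ converges in $C([-T,T];H^{1/2})$. The limit $u$ solves \eqref{NLS}, because $F$ is continuous from $H^{1/2}$ to $L^{4/3}$.

It remains to prove continuous dependence. Let $u_0^{(k)}\to u_0$ in $H^{1/2}$. Choose $E$ to bound the $L^2$ norms of these data for all large $k$. For fixed $j$, we have $\ve_{N_j}(u_0^{(k)})\to\ve_{N_j}(u_0)$. So for large $k$, the corresponding solutions are uniformly bounded in $H^{1/2}$ on $[-T,T]$, and they satisfy the tail bound \eqref{eq:tail} with twice the right side. They converge to $u$ in $C([-T,T];L^2)$ by Proposition \ref{prop:uniq}. Letting first $k\to\infty$ and then $j\to\infty$ gives convergence in $C([-T,T];H^{1/2})$.
\end{proof}

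\end{document}
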